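\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bfdef}[1]{{\bf \emph{#1}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title{Reality and transversality in all classical Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Mukhin-Tarasov-Varchenko theorem to every orthogonal and
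symplectic Grassmannian, maximal or not. For suitable forms on a space
of polynomials, Richardson varieties of isotropic subspaces meet
Schubert conditions osculating at positive points transversally and
only in real points. A second theorem attaches a quadric to each arc
of $\RP^1$, and gives the same conclusion for linear spaces lying on,
or tangent to, the quadrics of any disjoint arcs.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Mukhin-Tarasov-Varchenko theorem and its analogues}
\label{sec:MTV}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $0<d<m$ be integers, let $V=\CC_{m-1}[z]$ be the space of
polynomials of degree less than $m$, and put $X=\Gr(d,V)$. A subspace
of $V$ is \bfdef{real} if it has a basis of real polynomials. For
$a\in\CC$, let $F_i(a)\subset V$ consist of the multiples of
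$(z-a)^{m-i}$, and let $F_i(\infty)=\CC_{i-1}[z]$. These subspaces form
the \bfdef{osculating flags} $F(a)$. The group $\GL_2$ acts on $V$ by
M\"obius substitutions, with $gF(a)=F(ga)$.

A partition $\lambda=(\lambda^1\geq\dots\geq\lambda^d)$ with
$\lambda^1\leq m-d$ determines the Schubert variety
\[
X_\lambda(a)=\{x\in X\mid \dim(x\cap F_{m-d+i-\lambda^i}(a))\geq i
\text{ for } i=1,\dots,d\},
\]
of codimension $|\lambda|$, and its open cell $X^\circ_\lambda(a)$.
Write $\Wr(x;z)$ for the Wronskian of a basis of $x$. If $a\in\CC$ and
$x\in X^\circ_\lambda(a)$, then $\Wr(x;z)$ vanishes to order exactly
$|\lambda|$ at $a$~\cite{EH}. The value $\Wr(x;a)$ is a linear form in
the Pl\"ucker coordinates, and it cuts out the Schubert divisor $D(a)$.
We call an intersection \bfdef{transverse} at a point if the varieties
involved are smooth there and their conormal spaces are linearly
independent.

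\begin{theorem}[Mukhin-Tarasov-Varchenko \cite{MTV1,MTV2}]
\label{thm:MTV}
For distinct $a_1,\dots,a_k\in\RP^1$ and $\sum|\lambda_i|=\dim X$, the
varieties $X_{\lambda_i}(a_i)$ have a finite, transverse, real
intersection.
\end{theorem}

This was the conjecture of B.\ and M.\ Shapiro. Its history is told
in~\cite{Sot-F}, and \cite{KP,LP} contain later developments. The
search for analogues in other Lie types was begun by
Sottile~\cite{Sot-U}. The obvious setting is the form
\[
\Big\langle \sum_j b_j\tfrac{z^j}{j!},\ \sum_j c_j\tfrac{z^j}{j!}
\Big\rangle=\sum_j(-1)^j b_jc_{m-1-j}.
\]
It is $\GL_2$-invariant up to scalars, and $F_i(a)$ annihilates
$F_{m-i}(a)$. With this form, Purbhoo~\cite{Pur-OG} deduced from
Theorem~\ref{thm:MTV} the corresponding statement for the maximal
orthogonal Grassmannian $\OG(n,2n{+}1)$. For non-maximal isotropic
subspaces that statement is false, already on the quadric $\OG(1,5)$.
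Indeed, the Schubert divisors at $0$, $1$ and $\infty$ lead to
$f=z(z-1)(z-b)$, and $\langle f,f\rangle=4(b^2-b+1)$ has no real root.
It is false for Lagrangian Grassmannians as well~\cite{Sot-U}. In the
Lagrangian case, Purbhoo~\cite{Pur-LG} found a substitute, using a
different symplectic form and Schubert conditions restricted from $X$.

We show that every classical Grassmannian has a theorem of this second
kind. In the orthogonal case it is enough to delete the signs
$(-1)^j$ from the form; the example above then gives $4(b^2+5b+1)$. In
the symplectic case we use the form of~\cite{Pur-LG}. The result,
Theorem~\ref{thm:main}, is stated in Section~\ref{sec:statement} and
proved in Sections~\ref{sec:trans} and~\ref{sec:real}. In
Section~\ref{sec:quadrics} we impose conditions from any number of
quadratic forms at once (Theorem~\ref{thm:quadrics}).
Section~\ref{sec:more} draws consequences for Wronskians, Fano schemes
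and common tangents.

The proofs in~\cite{Pur-OG,Pur-LG} place the solutions inside a fibre
of the Wronski map whose roots are all prescribed. This is not possible
for non-maximal subspaces, since our conditions leave some roots of the
Wronskian free. Instead we turn a failure of transversality into a
deformation of the osculating flags, and show that total positivity
forbids it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The theorem for $\OG(d,m)$ and $\IG(d,2n)$}
\label{sec:statement}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Index the monomials symmetrically: let
$J=\{-\frac{m-1}2,-\frac{m-3}2,\dots,\frac{m-1}2\}$, and put
$w_s=z^{s+(m-1)/2}$ for $s\in J$. The \bfdef{reflected form} on $V$ is
\[
[f,g]=\langle f(-z),g(z)\rangle .
\]
It is symmetric and non-degenerate. We have $[w_s,w_{s'}]=0$ unless
$s'=-s$, and
\[
[w_s,w_{-s}]=\beta_s:=(\tfrac{m-1}2+s)!\,(\tfrac{m-1}2-s)!>0 .
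\]
We write $\perp$ and $*$ for orthogonal complements and adjoints with
respect to this form. Then
\begin{equation}
\label{eq:perp}
F_i(a)^\perp=F_{m-i}(-a).
\end{equation}
Define a subvariety $Y\subset X$ in one of two ways.

\smallskip\noindent
\emph{Orthogonal case.} Suppose $2d\leq m$. Let $Y=\OG(d,m)$ be the
variety of $d$-planes that are isotropic for $[\cdot,\cdot]$, and let
$K=\mathrm{SO}(V)$.

\smallskip\noindent
\emph{Symplectic case.} Suppose $m=2n+1$ and $d\leq n$. Following
\cite{Pur-LG}, let $H$ be the span of the $w_s$ with $s\neq0$, with the
symplectic form $\omega(w_s,w_{s'})=s^{-1}[w_s,w_{s'}]$. Let
$Y=\IG(d,2n)$ be the variety of $\omega$-isotropic $d$-planes in $H$,
and let $K=\mathrm{Sp}(H)$.

\smallskip
The flags $F(0)$ and $F(\infty)$, intersected with $H$ in the
symplectic case, are isotropic. Their stabilizers are opposite Borel
subgroups of $K$. The torus-fixed points of $Y$ are the spaces
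$x_S=\mathrm{span}\{w_s\mid s\in S\}$, where $S\subset J$, $|S|=d$ and
$S\cap(-S)=\emptyset$. The Schubert cell $C_S(0)$ consists of those
$x\in Y$ whose elements have the $w_s$, $s\in S$, as their lowest
monomials. The cell $C_S(\infty)$ is defined in the same way using
highest monomials. Their closures are the Schubert varieties $Y_S(0)$
and $Y_S(\infty)$, whose classes form dual bases of $H^*(Y)$.

The \bfdef{Richardson variety} $Y_{S,T}=Y_S(0)\cap Y_T(\infty)$ is
either empty or irreducible of the expected dimension. The cells
$C_S(0)$ and $C_T(\infty)$ meet transversally in $Y$, along a dense open
subset $Y^\circ_{S,T}$ of $Y_{S,T}$~\cite{Ric}. Each connected component
of $Y$ is itself a Richardson variety.

\begin{theorem}
\label{thm:main}
Let $Y$ be $\OG(d,m)$ or $\IG(d,2n)$, and let $Y_{S,T}$ be a Richardson
variety in $Y$. Suppose $a_1,\dots,a_k$ are distinct positive real
numbers and $\sum|\lambda_i|=\dim Y_{S,T}$. Then
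\begin{equation}
\label{eq:main}
Y_{S,T}\cap X_{\lambda_1}(a_1)\cap\dots\cap X_{\lambda_k}(a_k)
\end{equation}
consists of finitely many points, all of them real, and the
intersection is transverse.
\end{theorem}

The Lagrangian case, $Y=\IG(n,2n)$, goes back to~\cite{Pur-LG}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transversality at real points}
\label{sec:trans}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Two full flags $G,G'$ are \bfdef{opposite} if $G_i\cap G'_{m-i}=0$ for
all $i$. A lower unitriangular matrix is \bfdef{totally positive} if
each of its minors is positive, apart from those that vanish on all
lower triangular matrices. A tuple of $N\geq3$ real flags is
\bfdef{positive} if, for some real basis $e_1,\dots,e_m$, it equals
\[
(E',\ E,\ u_1E,\ u_1u_2E,\ \dots,\ u_1\dotsm u_{N-2}E),
\]
where $E_i=\mathrm{span}(e_1,\dots,e_i)$,
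$E'_i=\mathrm{span}(e_{m-i+1},\dots,e_m)$, and the $u_j$ are totally
positive. We use three standard facts from the work of
Lusztig~\cite{Lus} and Fock and Goncharov~\cite{FG}.
\begin{enumerate}
\item[(P1)] The flags in a positive tuple are pairwise opposite. Cyclic
rotations and subtuples of a positive tuple are positive.
\item[(P2)] The positive $N$-tuples form an open and closed subset of
the space of pairwise opposite $N$-tuples. (The totally positive
matrices form a connected component of the set of lower unitriangular
$u$ with $uE$ opposite to $E$.)
\item[(P3)] The osculating flags at distinct points of $\RP^1$, taken
in cyclic order, form a positive tuple.
\end{enumerate}

The next lemma rests on a familiar cross ratio inequality. Related
closedness arguments appear in the theory of positive
representations~\cite{GLW}.

\begin{lemma}
\label{lem:limit}
Let $(G^1,\dots,G^N)$ be a limit of positive tuples, with indices read
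modulo $N$, and let $i\neq j$. If $G^i$ is opposite to $G^{i+1}$ and
$G^j$ is opposite to $G^{j+1}$, then $G^i$ is opposite to $G^j$. In
particular, if every flag is opposite to its successor, then the tuple
is positive.
\end{lemma}

\begin{proof}
We may assume that $i,i+1,j,j+1$ are distinct. Fix $0<l<m$ and a
Euclidean structure. Put $\Delta(G,G')=|g\wedge g'|$, where $g$ and $g'$
are unit vectors in $\bigwedge^lG_l$ and $\bigwedge^{m-l}G'_{m-l}$. We
claim that every positive quadruple $(A,B,C,D)$ satisfies
\begin{equation}
\label{eq:cross}
\Delta(A,C)\,\Delta(B,D)\geq\Delta(A,D)\,\Delta(B,C).
\end{equation}
The ratio of the two sides does not depend on how the four wedge
vectors are scaled. For the quadruple $(E',E,u_1E,u_1u_2E)$ it equals
$\delta(u_1u_2)/\delta(u_1)$, where $\delta$ is the minor in rows
$l+1,\dots,m$ and columns $1,\dots,m-l$. The Cauchy-Binet expansion of
$\delta(u_1u_2)$ has non-negative terms, one of which is
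$\delta(u_1)\cdot1$. This proves~\eqref{eq:cross}.

By (P1) and continuity, \eqref{eq:cross} holds for
$(G^{i+1},G^j,G^{j+1},G^i)$. Its right side is non-zero, so
$\Delta(G^j,G^i)\neq0$ for every $l$. The last assertion follows
from~(P2).
\end{proof}

\begin{lemma}
\label{lem:rigid}
Let $\Psi$ be a real operator on $V$, and let $A,B\subset\RP^1$ each
contain at least $m$ points. If
$(1+\ep\Psi)F_1(b)\not\subset F_{m-1}(a)$ for all $a\in A$, $b\in B$
and $\ep\in\RR$, then $\Psi=0$.
\end{lemma}

\begin{proof}
Let $v_b$ be a real vector spanning $F_1(b)$, and let $\ell_a$ be a real
linear form with kernel $F_{m-1}(a)$. The function
$\ell_a(v_b)+\ep\,\ell_a(\Psi v_b)$ has no real zero, so
$\ell_a(\Psi v_b)=0$. The $v_b$ span $V$, and the $\ell_a$ span its
dual.
\end{proof}

Let $\nn(a)$ be the space of operators $\varphi$ with
$\varphi F_i(a)\subset F_{i-1}(a)$ for all $i$. The deformation in the
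next proof is a unipotent version of bending, in the sense of Thurston
and of Johnson and Millson~\cite{JM}.

\begin{proposition}
\label{prop:shear}
Let $y\subseteq y'$ be subspaces of $V$, and let $A\subset\RP^1$ be
finite. For $a\in A$, let $\varphi_a\in\nn(a)$ be a real operator with
$y\subset\ker\varphi_a$ and $\im\varphi_a\subset y'$. Suppose that
$\im\varphi_a\subset y$ when $0<a<\infty$, and that
$y'\subset\ker\varphi_a$ when $-\infty<a<0$. If $\sum_a\varphi_a=0$,
then every $\varphi_a$ is zero.
\end{proposition}

\begin{proof}
We may assume $0,\infty\in A$. Call the components of
$\RP^1\setminus A$ \emph{gaps}. For $t$ in a gap, put
$\Phi(t)=\sum_{-\infty<a<t}\varphi_a$. If $a<b$ are finite points of
$A$, then $a<0$ or $b>0$, and in either case $\varphi_a\varphi_b=0$.
Hence
\[
1+\ep\Phi(t)=\prod_{-\infty<a<t}(1+\ep\varphi_a),
\]
with $a$ increasing from left to right. This operator is invertible, so
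we can define flags
\[
G^\ep(t)=(1+\ep\Phi(t))F(t).
\]
The definition extends to each $a\in A$, because the two adjacent gaps
give the same flag there. For finite $a$, this holds because
$1+\ep\varphi_a$ fixes $F(a)$. At $\infty$, the two operators are $1$
and $1-\ep\varphi_\infty$, and both fix $F(\infty)$.

Let $\Sigma$ consist of $A$ together with $m$ points from each gap. Two
consecutive points of $\Sigma$ lie in the closure of one gap. Their
flags are obtained from two osculating flags by the same operator, so
they are opposite for all $\ep$. The set of $\ep\in\RR$ for which
$(G^\ep(t))_{t\in\Sigma}$ is positive contains $0$ by (P3), is open by
(P2), and is closed by Lemma~\ref{lem:limit}. It is therefore all of
$\RR$.

On the leftmost gap we have $\Phi=0$. Comparing it with any other gap,
(P1) and Lemma~\ref{lem:rigid} show that $\Phi=0$ there too. Thus all
$\varphi_a$ vanish.
\end{proof}

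The trace pairing identifies $T^*_xX$ with
\[
\mm_x=\{\varphi\in\mathrm{End}(V)\mid
\im\varphi\subset x\subset\ker\varphi\}.
\]
The conormal space to the orbit of $x$ under a subgroup of $\GL(V)$
consists of the elements of $\mm_x$ that are orthogonal to the Lie
algebra of that subgroup. For $X^\circ_\lambda(a)$ it is
$\mm_x\cap\nn(a)$. In the orthogonal case, $\psi$ is orthogonal to a
Borel subalgebra of $\mathfrak{so}(V)$ exactly when $\psi-\psi^*$ lies
in its nilradical. Since the two cells defining $Y^\circ_{S,T}$ are
transverse in $Y$, every conormal vector to $Y^\circ_{S,T}$ in $X$ has
the form
\begin{equation}
\label{eq:conormal}
\psi_0+\psi_\infty,\qquad\text{where }
\psi_a\in\mm_x\text{ and }\chi_a:=\psi_a-\psi_a^*\in\nn(a)
\text{ for }a=0,\infty .
\end{equation}
When $x$ is real, all of these spaces are defined over $\RR$, so it is
enough to consider real conormal vectors.

\begin{proposition}
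\label{prop:trans}
Let $a_1,\dots,a_k$ be distinct and positive, and let $x$ be a real
point of $Y^\circ_{S,T}\cap\bigcap_iX^\circ_{\lambda_i}(a_i)$. Then
$\sum|\lambda_i|\leq\dim Y_{S,T}$. If equality holds, the intersection
is transverse at $x$.
\end{proposition}

\begin{proof}
\emph{Orthogonal case.} Take a real relation
$\sum\varphi_i+\psi_0+\psi_\infty=0$ among conormal vectors, with
$\varphi_i\in\mm_x\cap\nn(a_i)$. Subtracting its adjoint gives
\[
\sum\varphi_i-\sum\varphi_i^*+\chi_0+\chi_\infty=0 .
\]
Adjoints of elements of $\mm_x$ lie in $\mm_{x^\perp}$, and
$\varphi_i^*\in\nn(-a_i)$ by~\eqref{eq:perp}. Hence
Proposition~\ref{prop:shear} applies with $y=x$ and $y'=x^\perp$, and
every $\varphi_i$ is zero. The conormal spaces are therefore
independent, which gives both assertions.

\emph{Symplectic case.} Let $L=z\frac{d}{dz}-n$, so that $Lw_s=sw_s$.
Put $y=L^{-1}(x)$ and $y'=x^\perp$. Then $\dim y=d+1$. Since $x$ is an
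$\omega$-isotropic subspace of $H=w_0^\perp$, we have $y\subseteq y'$.
Thus $\iota(x)=(y,y')$ defines an embedding of $Y$ in the variety
$\mathcal F$ of flags of dimensions $(d+1,\,2n+1-d)$. Using
$\dim Y=2d(n-d)+\binom{d+1}2$, we find
\[
\dim\mathcal F=2\dim Y+2(n-d).
\]
We now locate $\iota(x)$ relative to the osculating flags at $\pm a_i$,
$0$ and $\infty$.

By~\eqref{eq:perp}, $y'$ lies in a Schubert cell of codimension
$|\lambda_i|$ for $F(-a_i)$. Since $Lf=z^{n+1}(z^{-n}f)'$, the orders of
vanishing of $y$ at $a_i$ are $0$ together with those of $x$ increased
by one. So $y$ lies in a cell of codimension $|\lambda_i|$ for $F(a_i)$.

Relative to $F(0)$, the cell of $\mathcal F$ containing $\iota(x)$ is
described by giving label $1$ to $S\cup\{0\}$, label $3$ to $-S$, and
label $2$ to the rest of $J$. Its codimension is the number of
inversions, meaning pairs $s<s'$ in which $s$ has the larger label. Let
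$\nu$ be the number of positive elements of $S$. The codimension of
$C_S(0)$ in $Y$ counts the inversions among non-zero indices, up to the
symmetry $(s,s')\mapsto(-s',-s)$. This symmetry fixes $\nu$ of them.
There are $n-(d-\nu)$ further inversions involving $0$. The total is
$2\codim_YC_S(0)+n-d$, and the same computation applies at $\infty$.

We have found Schubert conditions on $\iota(x)$ of total codimension
\[
\dim\mathcal F+2\Big(\sum|\lambda_i|-\dim Y_{S,T}\Big).
\]
Their conormal spaces are $\mm_y\cap\nn(a_i)$ and
$\mm_{y'}\cap\nn(-a_i)$, together with the operators in $\nn(0)$ and in
$\nn(\infty)$ that map $V$ to $y'$, $y'$ to $y$, and $y$ to $0$. By
Proposition~\ref{prop:shear} they are independent. This proves the
inequality. When equality holds, it also shows that no non-zero vector
at $\iota(x)$ is tangent to all of these conditions.

In that case, let $\xi$ be tangent to $Y^\circ_{S,T}$ and to every
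$X^\circ_{\lambda_i}(a_i)$. Since $F_1(a_i)\not\subset H$, the cell
$X^\circ_{\lambda_i}(a_i)$ is transverse to $\Gr(d,H)$, so $\xi$ is
tangent to their intersection. Our description of $y$ and $y'$ at
$\pm a_i$ is valid on the whole of that intersection. Hence
$d\iota(\xi)$ is tangent to all the conditions above, and $\xi=0$. As
the codimensions in $X$ add up to $\dim X$, this is transversality.
\end{proof}

In particular, a real point of~\eqref{eq:main} cannot lie in a smaller
Richardson variety or a smaller Schubert variety. So \eqref{eq:main} is
transverse at each of its real points.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reality}
\label{sec:real}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We follow a strategy of Sottile~\cite{Sot-U}: find real points in a
degenerate configuration, and carry them to all other configurations by
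transversality. The second step uses the following principle. Suppose
that real subvarieties of $X$, whose codimensions add up to $\dim X$,
are translated continuously by elements of $\GL_m(\RR)$. If the
intersection is always transverse at its real points, then the number
of real points is constant. This follows from the implicit function
theorem and the compactness of $X(\RR)$. We refer to it as
\bfdef{constancy}.

For the first step, let $h_tf(z)=f(z/t)$, so that $h_tF(a)=F(ta)$ and
$h_tY=Y$. The next lemma is a local form of the degenerations used
in~\cite{EH,Spe}. In it, $P$ is either $X$ or $Y$, and $C_U(0)$ and
$C_U(\infty)$ are the opposite Schubert cells of $P$ through a fixed
point $x_U$.

\begin{lemma}
\label{lem:glue}
Let $Z$ and $Z'$ be germs of submanifolds of $P(\RR)$ at points
$x\in C_U(0)$ and $x'\in C_U(\infty)$. Suppose that each germ is
transverse to the corresponding cell and has complementary dimension.
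Then for small $t>0$ there is a point $x_t\in Z\cap h_tZ'$, with
$x_t\to x$ and $h_t^{-1}x_t\to x'$ as $t\to0$.
\end{lemma}

\begin{proof}
Root subgroups give real coordinates $(\xi,\eta)$ on the big cell
centred at $x_U$, in which $C_U(0)=\{\eta=0\}$ and
$C_U(\infty)=\{\xi=0\}$. In these coordinates
$h_t(\xi,\eta)=(A_t^{-1}\xi,B_t\eta)$, where $A_t$ and $B_t$ are
diagonal matrices of positive integer powers of $t$. The germs are
graphs, $Z=\{\xi=f(\eta)\}$ and $Z'=\{\eta=g(\xi)\}$. The point
$x_t=(\xi,B_t\eta)$ lies in $Z\cap h_tZ'$ when
\[
\xi=f(B_t\eta),\qquad \eta=g(A_t\xi).
\]
At $t=0$ this system has the solution $(f(0),g(0))$, and its Jacobian is
the identity. Apply the implicit function theorem.
\end{proof}

Different triples $(U,x,x')$ give different points $x_t$ when $t$ is
small. The following standard fact will rule out non-real components.

\begin{lemma}
\label{lem:stray}
Let $\pi:\mathcal Z\to M$ be a proper surjective morphism of irreducible
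complex varieties, with $M$ smooth, and let $\mu_j\to\mu$ in $M$. Then
every connected component of $\pi^{-1}(\mu)$ contains an accumulation
point of a sequence $x_j\in\pi^{-1}(\mu_j)$.
\end{lemma}

\begin{proof}
Let $\mathcal Z\to M'\to M$ be the Stein factorization. The components
of $\pi^{-1}(\mu)$ correspond to the points of $M'$ over $\mu$. The map
$M'\to M$ is a finite surjection from an irreducible variety to a normal
one, so it is open in the Euclidean topology. Hence each point over
$\mu$ is a limit of points over the $\mu_j$. Lift these to $\mathcal Z$
and use properness.
\end{proof}

The signs in our forms enter the count through the following
computation. Degrees are taken in the Pl\"ucker embedding of $X$.

\begin{lemma}
\label{lem:curve}
If $\dim Y_{S,T}=1$, then $Y_{S,T}\cap D(1)$ has $\deg Y_{S,T}$ real
points.
\end{lemma}

\begin{proof}
The curve is the closure of the orbit of $x_S$ under a root subgroup
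that fixes $F(0)$, and $T$ covers $S$ in the Bruhat order. Orbits of
this kind are given by pairs $p<q$ in $J$ with $p\in S$ and $q\notin S$
(and $q\neq0$ in the symplectic case). There are three types, which we
call moves. In each, $u$ is the parameter, and the basis vectors of
$x_S$ that are not mentioned stay fixed.
\begin{enumerate}
\item[(i)] Either $q\neq0$ and $-q\notin S$, or we are in the symplectic
case and $q=-p$. Then $w_p\mapsto w_p+uw_q$. The orbit is a line, and
the move replaces $p$ by $q$.
\item[(ii)] We have $-q\in S$ and $q\neq-p$. Then $w_p\mapsto w_p+uw_q$
and $w_{-q}\mapsto w_{-q}-\kappa uw_{-p}$. Here
$\kappa=\beta_q/\beta_p$ in the orthogonal case, and
$\kappa=p\beta_q/(q\beta_p)$ in the symplectic case. The orbit is a
conic, and the move replaces $\{p,-q\}$ by $\{q,-p\}$.
\item[(iii)] We are in the orthogonal case and $q=0$. Then
$w_p\mapsto w_p+uw_0-\frac12\kappa u^2w_{-p}$, with
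$\kappa=\beta_0/\beta_p$. The orbit is a conic, and the move replaces
$p$ by $-p$.
\end{enumerate}
Every move goes up in the Bruhat order, so a cover is not a composite of
two moves. This has two consequences for covers of types (ii) and (iii).

First, $\kappa>0$. Otherwise we are in the symplectic case with
$p<0<q$, and the move is the composite of the moves $(p,-p)$ and
$(-q,q)$.

Second, no $s\in S$ has $|s|$ strictly between $|p|$ and $|q|$. Suppose
there is such an $s$. In type (ii), the pairs $(p,q)$ and $(-q,-p)$ give
the same move, so we may assume $p<s<q$. The move is then $(s,q)$
followed by $(p,s)$. In type (iii), the move is $(s,0)$ followed by
$(p,s)$ if $s<0$, and it is $(p,-s)$ followed by $(-s,0)$ if $s>0$.

Let $S_0\subset S$ index the basis vectors that stay fixed, and put
\[
\rho(v)=\prod_{s\in S_0}(v-s),\qquad
\sigma(v)=\rho(v)\rho(-v)=\prod_{s\in S_0}(s^2-v^2).
\]
By the second consequence, $\sigma(p)\sigma(q)>0$ in type (ii), and
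$\sigma(p)>0$ in type (iii). At $z=1$, the Wronskian of a list of
monomials is the Vandermonde determinant of their exponents. Up to a
non-zero constant, the equation of $D(1)$ on the orbit is therefore
\begin{align*}
\text{(i)}\quad&\rho(p)+u\rho(q),\\
\text{(ii)}\quad&-(p+q)\rho(p)\rho(-q)
+2u\big(\kappa p\,\sigma(p)-q\,\sigma(q)\big)
+\kappa u^2(p+q)\rho(q)\rho(-p),\\
\text{(iii)}\quad&\rho(p)+u\rho(0)-\tfrac12\kappa u^2\rho(-p).
\end{align*}
The leading coefficients are non-zero. The discriminants of the two
quadratics are
\[
4\big(\kappa p\,\sigma(p)-q\,\sigma(q)\big)^2
+4\kappa(p+q)^2\sigma(p)\sigma(q)
\qquad\text{and}\qquad \rho(0)^2+2\kappa\,\sigma(p),
\]
and both are positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $e=\dim Y_{S,T}$. For a list $b=(b_1,\dots,b_e)$ of positive
numbers, repetitions allowed, put
\[
\Omega(b)=\Big\{x\in Y_{S,T}\ \Big|\
\prod_i(z-b_i)\text{ divides }\Wr(x;z)\Big\}.
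\]
If $b$ contains $a_i$ with multiplicity $e_i$, then $\Omega(b)$ is the
union of the intersections~\eqref{eq:main} with $|\lambda_i|=e_i$. By
Proposition~\ref{prop:trans}, each real point of $\Omega(b)$ is isolated
in every one of these that contains it, and hence is isolated in
$\Omega(b)$. It remains to show that $\Omega(b)$ has no other points.

\emph{Step 1: if the $b_i$ are distinct, then $\Omega(b)$ has at least
$\deg Y_{S,T}$ real points.} By constancy, it is enough to check this
for one choice of $b$. We use induction on $e$. If $e=0$ then
$Y_{S,T}=\{x_S\}$, and the case $e=1$ is Lemma~\ref{lem:curve}. For
$e\geq2$, put
\[
Z=Y_T(\infty)\cap D(b_2)\cap\dots\cap D(b_e),\qquad
Z'=Y_S(0)\cap D(1).
\]
Let $U$ cover $S$. Then $Z'\cap Y_U(\infty)$ has $\deg Y_{S,U}$ real
points, and by induction $Z\cap Y_U(0)$ has at least $\deg Y_{U,T}$. By
Proposition~\ref{prop:trans}, these points lie in the open cells, and
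the germs of $Z$ and $Z'$ there satisfy the hypotheses of
Lemma~\ref{lem:glue} with $P=Y$. So for small $t$, the number of real
points of $Z\cap h_tZ'=\Omega(t,b_2,\dots,b_e)$ is at least
\[
\sum_U\deg Y_{S,U}\cdot\deg Y_{U,T}=\deg Y_{S,T}.
\]
The equality holds because the classes $[Y_U(0)]$ and $[Y_U(\infty)]$
are dual bases.

\emph{Step 2: if the $b_i$ are distinct, then $\Omega(b)$ is real.} Let
$M$ be the space of $e$-tuples of linear forms in the Pl\"ucker
coordinates, and let $\mathcal Z\subset M\times Y_{S,T}$ be the locus
where they all vanish. It is a vector bundle over $Y_{S,T}$, so it is
irreducible. It maps properly onto $M$, and a general fibre has
$\deg Y_{S,T}$ points. The set $\Omega(b)$ is the fibre over the tuple
$\mu(b)$ whose $i$th entry is the divided difference of $\Wr(x;z)$ at
$b_1,\dots,b_i$.

Take general points $\mu_j\to\mu(b)$. Each transverse point found in
Step~1 is a limit of points of the fibres over the $\mu_j$, and this
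uses up those fibres. By Lemma~\ref{lem:stray}, every connected
component of $\Omega(b)$ contains one of the points from Step~1. These
are isolated, so they make up all of $\Omega(b)$.

\emph{Step 3: $\Omega(b)$ is real for all $b$.} The tuple $\mu(b)$
depends continuously on $b$. Approximate $b$ by lists with distinct
entries. By Step~2 and Lemma~\ref{lem:stray}, every connected component
of $\Omega(b)$ contains a real point. That point is isolated, so it is
the whole component.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The theorem for several quadrics}
\label{sec:quadrics}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In the orthogonal case of Theorem~\ref{thm:main}, one may think of the
reflected form as occupying the arc $[-\infty,0]$, and of the Schubert
conditions as occupying points outside it. We now allow any number of
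arcs.

Orient $\RP^1$, and let $I=[p,q]$ be the closed arc running from $p$ to
$q\neq p$. Let $r_I$ be the M\"obius involution that fixes $p$ and $q$,
lifted to $\GL_2(\RR)$. Put
\[
[f,g]_I=\langle r_If,g\rangle .
\]
Up to a scalar this is a M\"obius translate of the reflected form. It is
therefore symmetric, and the orthogonal complement of the flag $F(a)$ is
$F(r_Ia)$. Let $Q_I\subset\PP(V)$ be its quadric. For finite $p$ and
$q$, the quadric is
\[
\sum_j j!\,(m-1-j)!\,c_jc_{m-1-j}=0,\qquad\text{where }
f=\sum_jc_j(z-p)^j(z-q)^{m-1-j}.
\]
A \bfdef{condition on $I$} is a subvariety of $X$ of one of the
following two kinds.
\begin{enumerate}
\item[(R)] A Richardson variety, relative to $F(p)$ and $F(q)$, in the
variety of $d$-planes that are isotropic for $[\cdot,\cdot]_I$.
\item[(T)] The tangency locus $T_c(I)$, consisting of the $x\in X$ on
which $[\cdot,\cdot]_I$ has corank at least $c$. Here
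$1\leq c\leq\min(d,m-d)$ and $2c<m$.
\end{enumerate}
The locus $T_c(I)$ is irreducible of codimension $\binom{c+1}2$. By
Witt's theorem, the subspaces of a given corank form one orbit of the
orthogonal group. (In the omitted case $2c=m$, the locus is a union of
two conditions of kind (R).)

\begin{theorem}
\label{thm:quadrics}
Let $I_1,\dots,I_l\subset\RP^1$ be pairwise disjoint closed arcs, and
let $Z_j$ be a condition on $I_j$. Let $a_1,\dots,a_k\in\RP^1$ be
distinct points outside the arcs. Suppose that
$\sum\codim Z_j+\sum|\lambda_i|=\dim X$, and that the intersection
number $N=\int_X\prod[Z_j]\prod[X_{\lambda_i}]$ is not zero. Then
\begin{equation}
\label{eq:quadrics}
Z_1\cap\dots\cap Z_l\cap
X_{\lambda_1}(a_1)\cap\dots\cap X_{\lambda_k}(a_k)
\end{equation}
is a transverse intersection consisting of $N$ real points.
\end{theorem}

\begin{proof}
\emph{Step 1: conormal vectors.} Let $x$ be a real point
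of~\eqref{eq:quadrics}. Stratify each variety by Schubert cells, by open
Richardson varieties, or by corank, as appropriate. We will show that
the conormal spaces of the strata through $x$ are independent. It
follows that these are the open strata, and that \eqref{eq:quadrics} is
transverse at $x$. This part of the proof does not use $N\neq0$.

Take a real relation $\sum\varphi_i+\sum\psi_j=0$ in $\mm_x$, where
$\varphi_i\in\nn(a_i)$ and $\psi_j$ is conormal to the stratum of $Z_j$.
Any two elements of $\mm_x$ have product zero.

Fix one arc $I_j=[p,q]$. Write $\psi=\psi_j$, and take adjoints with
respect to $[\cdot,\cdot]_{I_j}$. We claim that there are invertible
real operators $u_j(\ep)$, continuous in $\ep\in\RR$, with $u_j(0)=1$
and
\begin{equation}
\label{eq:match}
u_j(\ep)F(p)=F(p),\qquad
u_j(\ep)(1+\ep\psi^*)F(q)=(1+\ep\psi)F(q).
\end{equation}
For kind (T) we have $\psi=\psi^*$, and we take $u_j=1$. For kind (R),
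write $\psi=\psi_p+\psi_q$ as in~\eqref{eq:conormal}, with
$\chi_p\in\nn(p)$ and $\chi_q\in\nn(q)$. Since $x$ is isotropic,
$\alpha^*\beta=0$ for all $\alpha,\beta\in\mm_x$. Hence
$\psi^*\psi=\psi^*\chi_p=\chi_p\psi=0$, and
\[
(1-\ep\psi^*)(1-\ep\chi_p)(1+\ep\psi)=1+\ep\chi_q .
\]
Thus $u_j(\ep)=(1-\ep\chi_p)^{-1}$ satisfies~\eqref{eq:match}.

\emph{Step 2: shearing and reflecting.} Now let \emph{gaps} be the
components of the complement of all the arcs and all the points $a_i$.
Choose a real function $\Phi$ with values in $\mm_x$ that is constant on
each gap, jumps by $\varphi_i$ across $a_i$, and jumps by $\psi_j$
across $I_j$. This is possible because the jumps add up to zero. Let
$\Sigma$ consist of the $a_i$, the endpoints of the arcs, and $m$ points
from each gap. For $t\in\Sigma$, put
\[
G^\ep(t)=(1+\ep\Phi(t))F(t),
\]
evaluating $\Phi$ on a gap whose closure contains $t$. At $a_i$ both
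choices give the same flag. Consecutive flags of the tuple $G^\ep$ are
opposite for all $\ep$, except possibly at the two ends of an arc.

To control those pairs, we fill in one arc at a time with a mirror image
of $G^{-\ep}$. Fix $I_j=[p,q]$ and put $r=r_{I_j}$. Subtracting a
constant from $\Phi$ multiplies all the flags of $G^\ep$ by one
operator, so in constructing the $j$th tuple we may assume $\Phi(p)=0$
and $\Phi(q)=\psi_j$. Define a tuple $G_j^\ep$, indexed by
$\Sigma\cup r\Sigma$, by
\[
G_j^\ep(t)=G^\ep(t),\qquad
G_j^\ep(rt)=u_j(\ep)\,G^{-\ep}(t)^\perp
=u_j(\ep)\big(1+\ep\Phi(t)^*\big)F(rt)
\]
for $t\in\Sigma$, where $\perp$ refers to $[\cdot,\cdot]_{I_j}$. We have
$\Sigma\cap r\Sigma=\{p,q\}$, and by~\eqref{eq:match} the two
definitions agree there.

Let $\mathcal E$ be the set of $\ep$ for which $G^{\pm\ep}$ and all the
$G_j^{\pm\ep}$ are positive. By (P3) and (P2), $\mathcal E$ contains $0$
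and is open. Let $\ep$ be in its closure. In $\Sigma\cup r\Sigma$, the
successor of $q$ lies in the gap after $q$. The successor of $p$ is the
mirror image of a point in the gap before $p$. So in $G_j^{\pm\ep}$ the
flags at $p$ and $q$ are each opposite to their successors. By
Lemma~\ref{lem:limit}, they are opposite to each other.

This holds for every $j$, so all consecutive flags of $G^\ep$ and of
$G^{-\ep}$ are opposite. Up to an invertible operator, each consecutive
pair of $G_j^{\pm\ep}$ is either such a pair or the orthogonal
complement of one. By Lemma~\ref{lem:limit} again, $\ep\in\mathcal E$.
Hence $\mathcal E=\RR$.

Now apply Lemma~\ref{lem:rigid} to any two gaps, taking $\Psi$ to be the
difference of the two values of $\Phi$. We conclude that $\Phi$ is
constant, so all the $\varphi_i$ and $\psi_j$ vanish. This proves
transversality at real points. By constancy, the number of real points
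does not change as the arcs and points move while staying disjoint.

\emph{Step 3: there are at least $N$ real points.} We prove this for all
$N\geq0$. First let $l=k=1$. For kind (R), the claim is a M\"obius
translate of Theorem~\ref{thm:main}.

For kind (T), we may take $I_1=[-1,1]$ and $a_1=\infty$. Then
$r_{I_1}(z)=1/z$, so the monomials $1,z,\dots,z^{m-1}$ are orthogonal,
and the values $[z^i,z^i]_{I_1}$ alternate in sign. By the formula of
Harris and Tu~\cite{HT},
\[
[T_c(I_1)]=2^c[X_{(c,c-1,\dots,1)}].
\]
So $N=0$ unless $X_{\lambda_1}(\infty)$ is the dual Schubert variety, in
which case $N=2^c$. That variety is defined by
$x\supset F_{d-c}(\infty)$ and
$\dim(x\cap F_{d-c+2i}(\infty))\geq d-c+i$ for $1\leq i\leq c$. Each
plane $\mathrm{span}(z^{d-c+2i-2},z^{d-c+2i-1})$ contains two real
isotropic lines. Adding one line from each plane to $F_{d-c}(\infty)$
gives $2^c$ real points of the intersection.

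In general we use induction on $l$. The case $l=0$ is
Theorem~\ref{thm:MTV}. For $l\geq1$, apply a M\"obius transformation
that puts $I_l$ in $(0,\infty)$, and the other arcs and points in
$(-\infty,0)$. Let $Z'=Z_l$. Let $Z$ be the intersection of the other
conditions, and let $\zeta$ be the product of their classes.

Consider the opposite cells $C_U(0)$, $C_U(\infty)$ of $X$ with
$\codim C_U(0)=\codim Z'$. By induction, $Z\cap\overline{C_U(0)}$ has at
least $\int\zeta\,[\overline{C_U(0)}]$ real points. By the case $l=k=1$,
$Z'\cap\overline{C_U(\infty)}$ has at least
$\int[Z'][\overline{C_U(\infty)}]$. By Steps~1 and~2, all of these points
are transverse and lie in the open cells. For small $t$,
Lemma~\ref{lem:glue} with $P=X$ gives at least
\[
\sum_U\int\zeta\,[\overline{C_U(0)}]\cdot
\int[Z'][\overline{C_U(\infty)}]=N
\]
real points of $Z\cap h_tZ'$. Since $h_tZ'$ is the same condition placed
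on the arc $tI_l$, constancy completes the step.

\emph{Step 4: there are no other points.} Let $M=\GL(V)^{l+k}$, and let
$\mathcal Z\subset M\times X$ be the family of intersections of
translates of our $l+k$ varieties. These varieties are irreducible, and
$X$ is homogeneous with connected stabilizers, so $\mathcal Z$ is
irreducible. By Kleiman's theorem~\cite{Kle}, a general fibre over $M$
has $N$ points. As $N>0$, the projection to $M$ is surjective. Exactly as
in Step~2 of the proof of Theorem~\ref{thm:main},
Lemma~\ref{lem:stray} shows that the $N$ transverse real points make up
all of~\eqref{eq:quadrics}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Consequences}
\label{sec:more}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Theorem~\ref{thm:MTV} is often stated as follows: a space of polynomials
is real if all the roots of its Wronskian are real. For isotropic spaces
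we obtain a rule of Descartes type, in which only some of the roots
matter.

\begin{corollary}
Let $Y$ be $\OG(d,m)$ or $\IG(d,2n)$, and let $x\in Y$. Then $\Wr(x;z)$
has at most $\dim Y$ positive roots, counted with multiplicity. If it
has exactly $\dim Y$, then $x$ is real. For $x\in Y_{S,T}$, the same
holds with $\dim Y_{S,T}$ in place of $\dim Y$.
\end{corollary}

\begin{proof}
If $x\in Y_{S,T}$ and $\Wr(x;z)$ has at least $\dim Y_{S,T}$ positive
roots, then $x$ lies in an intersection~\eqref{eq:main}, so it is real.
Proposition~\ref{prop:trans} now shows that there are no further
positive roots. For the first two assertions, take $Y_{S,T}$ to be the
component of $Y$ containing $x$.
\end{proof}

Taking $k=0$ in Theorem~\ref{thm:quadrics} gives statements that involve
only quadrics.

\begin{corollary}
\label{cor:quadrics}
Let $I_1,\dots,I_l$ be any pairwise disjoint closed arcs of $\RP^1$.
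\begin{enumerate}
\item If $l\geq2$ and $l\binom{d+1}2=d(m-d)$, then the Fano scheme of
projective $(d-1)$-planes on $Q_{I_1}\cap\dots\cap Q_{I_l}$ is finite
and reduced, and all of its points are real.
\item If $m\geq3$ and $l=d(m-d)$, then exactly $2^l\deg X$ projective
$(d-1)$-planes are tangent to all of $Q_{I_1},\dots,Q_{I_l}$, and all of
them are real.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) we have $2d<m$, and we take $Z_j=T_d(I_j)$. The intersection
number is not zero, because for $l\geq2$ the Fano scheme of general
quadrics is non-empty~\cite{DM}. In (2) we take $Z_j=T_1(I_j)$, whose
class is twice the hyperplane class.
\end{proof}

For example, part (1) covers the $16$ lines on two quadrics in $\PP^4$,
the $512$ lines on four quadrics in $\PP^7$, and the $1024$ planes on
three quadrics in $\PP^8$. Sottile and Theobald~\cite{ST} proved, by a
perturbation argument, that some real quadrics have $2^l\deg X$ real
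common tangents. Part (2) gives explicit ones, with no smallness
condition on the arcs.

Theorem~\ref{thm:main} allows two arbitrary Schubert conditions of $Y$.
The remaining conditions are restricted from $X$, and the flags $F(a_i)$
that define them are not isotropic. The numbers it realizes by real
points are thus the structure constants of $H^*(Y)$ as a module over
$H^*(X)$. We have not decided whether every Schubert problem on a
non-maximal $Y$, posed with three or more isotropic flags, can have all
of its solutions real. For $\IG(n,2n)$, Purbhoo~\cite{Pur-LG} derived a
tableau rule for the module structure by following real solutions as the
$a_i$ move. Theorem~\ref{thm:main} provides the reality and
transversality needed to attempt the same for every classical
Grassmannian.

\end{document}
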